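# Deterministic Counting Lovász Local Lemma with Unbounded Degree and Domain Size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm for approximately counting the solutions of general constraint satisfaction problems (CSPs) in the optimal local lemma regime. Neither the degree nor the domain size appears in the exponent of its running time. Let every constraint involve at most $k$ variables, meet at most $\Delta$ constraints, and fail with probability at most $p$ under a product distribution. If
$$4\mathrm e\,p\,\Delta^2\le 1,$$
then the probability of satisfying all constraints is computed within relative error $\varepsilon$ in time $(N/\varepsilon)^{C(k)}$, where $N$ is the input length. The same holds under the asymmetric form of this condition. Every fixed width therefore admits an FPTAS, for all degrees and domain sizes at once. The best previous deterministic exponent was $O(k\Delta\log q)$ for domain size $q$.

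For $k$-SAT we reduce the exponent from $O(k\Delta)$ to $O(k^2\log k)$. An exponent independent of $k$ would yield an FPTAS for DNF counting.

The main ingredient is a new expansion that deletes at most $k$ variables per step. Its terms can be summed without being listed.

## 1. Introduction

A CSP formula $\Phi=(V,\mathcal Q,\mathcal C)$ has $n$ variables and $m$ constraints. Each variable $v\in V$ takes a value in a finite domain $Q_v$. Each constraint $c\in\mathcal C$ forbids some assignments of a nonempty set $\mathsf{vbl}(c)\subseteq V$.

The variables are drawn independently from given distributions $\pi_v$, and $\mathbb P$ denotes the product law. Let $p_c$ be the probability that $c$ is violated. We want to compute
$$Z_\Phi=\mathbb P[\text{no constraint is violated}].$$
For uniform $\pi_v$, this is the number of solutions up to normalization. The relevant parameters are:

- the *domain size* $q=\max_v|Q_v|$ and the *width* $k=\max_c|\mathsf{vbl}(c)|$;
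- the *constraint degree* $\Delta$, the largest number of constraints sharing a variable with one constraint, itself included;
- the *violation probability* $p=\max_c p_c$.

By the Lovász local lemma (LLL) [EL75], $Z_\Phi>0$ when $\mathrm ep\Delta\le1$. A solution can then be found efficiently [MT10].

**The counting LLL.** Counting and sampling need a stronger condition, because they are NP-hard once $p\Delta^2$ exceeds a constant [BGGGŠ19, GGW23]. Moitra [Moi19] gave an algorithm for $k$-SAT under a condition $p\Delta^{O(1)}\lesssim1$, and Jain, Pham and Vuong [JPV21] treated general CSPs. These algorithms are polynomial only for bounded $k$ and $\Delta$.

Randomization removed this restriction, first for $k$-SAT [FGYZ21]. He, Wang and Yin [HWY22] did so for general CSPs with $kq^2p\Delta^5\lesssim1$. They asked for a better exponent, for the removal of the factors $k$ and $q$, and for non-uniform and asymmetric versions.

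For randomized algorithms these questions are now answered. Liu, Wang, Yin, Zhang and Zhou [LWYZZ26] reached
$$4\mathrm e\,p\,\Delta^2\le1. \tag{1}$$
Achlioptas [Ach26] and Jain, Mizgerd and Pham [JMP26] gave asymmetric versions. Write $\Gamma^2(c)$ for the constraints at distance one or two from $c$ in the dependency graph. We say that $\Phi$ satisfies $\mathrm{LLL}(\alpha)$ if there is $x\in(0,1)^{\mathcal C}$ with
$$p_c\le \alpha\,x_c\prod_{c'\in\Gamma^2(c)}(1-x_{c'})\qquad\text{for all }c\in\mathcal C. \tag{2}$$
An FPRAS under $\mathrm{LLL}(1/100)$ is given in [JMP26].

**Challenges for deterministic counting.** Deterministic algorithms have kept pace with the threshold [HWY23, WY24, LWYZZ26], but their running times still have the degree in the exponent. The best bound under (1) is $(n\Delta/\varepsilon)^{O(k\Delta\log q)}$ [LWYZZ26]. There are two costs. The algorithm lists $\Delta^{\Theta(\log(n/\varepsilon))}$ clusters of violated constraints. The weight of each cluster is then a counting problem on about $k\Delta\log(n/\varepsilon)$ variables, which need not satisfy any local lemma condition.

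The first cost is familiar from spin systems [Wei06, PR17]. Yin and Zhang [YZ26] recently removed it for the hard-core model, the zero-field Ising model and graph colorings. They compress a high-temperature expansion and then extrapolate analytically.

Those models have pairwise interactions. General CSPs have higher-order interactions, and they need not be weakly coupled. Suppose that one value of one variable has probability $p=\Theta(\Delta^{-2})$ and violates $\Delta$ constraints. The generating function of the number of violations is then $1-p+py^\Delta$. It has zeros within $O(\log\Delta/\Delta)$ of the unconstrained point $y=1$. So the usual expansion in the strength of the constraints has no radius of convergence independent of $\Delta$.

### 1.1 Our results

The input lists the rational distributions $\pi_v$ and the violating assignments of each constraint. Its length is $N$.

**Theorem 1.1.** *There is a deterministic algorithm that, given $\varepsilon\in(0,1)$ and a CSP formula $\Phi$ of width $k$ satisfying $\mathrm{LLL}(1/4)$, outputs $\hat Z$ with $(1-\varepsilon)Z_\Phi\le\hat Z\le(1+\varepsilon)Z_\Phi$ in time*
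$$(N/\varepsilon)^{2^{O(k)}}.$$
*In particular, this holds under (1), with no restriction on $\Delta$, $q$ or the $\pi_v$.*

The algorithm does not need the vector $x$. For every fixed width, the theorem derandomizes the approximation schemes of [LWYZZ26] and [JMP26] throughout their regimes. If the variables are uniform and the constraints are given by an evaluation oracle, we first tabulate them. The time is then $(nq\Delta/\varepsilon)^{2^{O(k)}}$.

**Example 1.2.** Fix $k$, and consider $k$-uniform hypergraphs whose maximum degree $d$ is part of the input. Theorem 1.1 gives an FPTAS for:

- the number of $q$-colorings with no monochromatic edge, when $q^{k-1}\ge4\mathrm ek^2d^2$;
- the number of $q$-colorings in which no edge has $j$ vertices of one color (the robust colorings of [HWY22]), when $q^{j-1}\ge4\mathrm e\binom kjk^2d^2$;
- the independence polynomial at $\lambda>0$, when $\lambda^k\le(4\mathrm ek^2d^2)^{-1}$.

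#### 1.1.1 Unbounded width

We do not obtain polynomial time when $k$ grows. The same expansion does give the following bounds.

**Theorem 1.3.** *The task in Theorem 1.1 can also be done deterministically in time $\exp(\mathrm{poly}(k,\log(N/\varepsilon)))$. If the variables are uniform Boolean, $k\ge2$ and (1) holds, it can be done in time $(N/\varepsilon)^{O(k^2\log k)}$.*

For $k$-SAT the previous exponent $O(k\Delta)$ can be of order $k2^{k/2}$. The new bound is quasi-polynomial for all $k$, since the answer $1$ is accurate enough once $2^k\ge2m/\varepsilon$.

Appendix B gives two obstacles to removing $k$ from the exponent. With an evaluation oracle, a deterministic algorithm needs $\Omega(q^k)$ queries. With explicit constraints, an absolute exponent would give an FPTAS for DNF counting. For that problem the best published bound we know is quasi-polynomial [GMR13].

#### 1.1.2 Probabilistic inference

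**Theorem 1.4.** *Under (1), for any $v\in V$ and $a\in Q_v$, the probability that $v$ takes the value $a$ given that all constraints hold can be computed deterministically within additive error $\varepsilon$ in time $(N/\varepsilon)^{2^{O(k)}}$.*

### 1.2 Technique overview

**An expansion that deletes few variables.** The 2-tree expansion of [LWYZZ26] separates a violated constraint from the rest of the formula by deleting up to $\Delta^2$ constraints around it. The deleted sets overlap, so whether a constraint survives depends jointly on all earlier steps.

We delete only the variables of the violated constraint. We then move the rest of the formula to a fresh copy of the variables, one variable at a time. Each error term contains another violated constraint, at distance two from an earlier one and disjoint from all of them. This keeps the scale $p\Delta^2$ and loses a factor $O(k)$. Decoupling by interpolation between copies is a classical idea in cluster expansions [Bry86], and the use of disjoint violated constraints goes back to [Alo91].

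**Summing without listing.** Because the deleted sets are disjoint, the indicator that a variable has been deleted is a *sum* over earlier steps. As a result, all terms with a given tree shape add up to a multiple of one probability: the probability that a polynomial of degree $O(k)$ vanishes on a tree-indexed Markov chain. Only polynomially many shapes matter.

We estimate this probability by contracting the tree and keeping a small sample at each step. The sample is chosen by the greedy form of Maurey's argument [Pis81], also known as kernel herding [CWS10]. The inner products it needs are probabilities of the same kind with smaller degree. This use of Cauchy–Schwarz to lower the degree is in the spirit of [BNS92, Vio09].

**Recovering the constant.** We switch each constraint on with probability $z=O(1/k)$, which pays for the lost factor, and then extrapolate to $z=1$. The required zero-free disc comes from a complex version of the inequality of Haeupler, Saha and Srinivasan [HSS11], proved by the distance-two argument of [LWYZZ26]. Counting through zero-freeness is Barvinok's method [Bar16]. The two-stage design, compression followed by extrapolation, appears earlier in [YZ26].

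## 2. Notations for CSP

Let $V=\{0,\dots,n-1\}$, assume $m\ge1$, and fix a linear order on $\mathcal C$. Let $\Gamma(b)$ be the set of other constraints that share a variable with $b$. Let $\Lambda(b)$ be the set of variables of the constraints in $\Gamma(b)\cup\{b\}$.

For $U\subseteq V$, let $I_U$ be the indicator that every constraint with $\mathsf{vbl}(c)\subseteq U$ is satisfied. For $v\in U$, put
$$Z(U)=\mathbb E[I_U],\qquad r(U,v)=\frac{Z(U-v)}{Z(U)}-1\ge0.$$
All $Z(U)$ are positive in our regime (Lemma 4.1). Telescoping gives
$$\ln Z_\Phi=-\sum_{v\in V}\ln\bigl(1+r(\{0,\dots,v\},v)\bigr). \tag{3}$$

The inequality $\mathrm ep\Delta^2\le\alpha$ implies $\mathrm{LLL}(\alpha)$. To see this, take $x_c=\Delta^{-2}$ and use $|\Gamma^2(c)|\le\Delta^2-1$. When $\Delta=1$, take $x_c=1/2$.

Let $F(y)=\mathbb E[y^{\#\text{violated constraints}}]$, so that $F(0)=Z_\Phi$. For $z\in(0,1)$, define the *thinned formula* $\Phi_z$ as follows. Each constraint gets a private Boolean variable, its *coin*, which equals $1$ with probability $z$. The new constraint is violated when the old one is violated and its coin is $1$.

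The formula $\Phi_z$ has width $k+1$ and the same dependency graph as $\Phi$. Moreover,
$$Z_{\Phi_z}=F(1-z),\qquad\text{and $\mathrm{LLL}(\alpha)$ for $\Phi$ implies $\mathrm{LLL}(z\alpha)$ for $\Phi_z$.} \tag{4}$$

## 3. The Counting Algorithm

### 3.1 The main counting algorithm

We use a standard interpolation estimate, proved in Appendix A.

**Lemma 3.1.** *Let $\beta\in(0,1/2]$ be rational, let $T\ge1$ be an integer, and put $z_j=\beta(T+j)/(2T)$ for $1\le j\le T$. There are rationals $\omega_1,\dots,\omega_T$, computable in time polynomial in $T$ and the length of $\beta$, such that $\sum_j|\omega_j|\le22^T$ and*
$$\Bigl|f(0)-\sum_j\omega_jf(1-z_j)\Bigr|\le \mathrm e^{-\beta T/2}\max_{|y|\le1}|f(y)|$$
*for every $f$ holomorphic near the closed unit disc.*

The subroutine $\mathsf{Ratio}(\Phi,U,v,\eta)$ of Section 3.3 estimates $r(U,v)$ within $\eta$. It applies to formulas of width at most $k$ that satisfy $\mathrm{LLL}(1/(48k))$.

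> **Algorithm 1:** $\mathsf{Count}(\Phi,\varepsilon)$
>
> 1. Set $\beta=\frac1{12(k+1)}$, $\;T=\lceil\frac2\beta\ln\frac{8m}\varepsilon\rceil$ and $\eta=\frac{\varepsilon}{8(n+m)22^T}$.
> 2. For $j=1,\dots,T$, compute an estimate $\hat f_j$ of $\ln Z_{\Phi_{z_j}}$ from (3). Obtain each ratio from $\mathsf{Ratio}$ with accuracy $\eta$, replacing negative estimates by $0$.
> 3. Return $\exp(\sum_j\omega_j\hat f_j)$.

### 3.2 Sweeps and diagrams

For $u\in\mathsf{vbl}(b)$, let
$$\mathcal K(u,b)=\{c\in\Gamma(b):\ u\notin\mathsf{vbl}(c)\ \text{ or }\ c<b\}.$$
Let $H_{U,u,b}$ be the indicator that $b$ is violated and every $c\in\mathcal K(u,b)$ with $\mathsf{vbl}(c)\subseteq U$ is satisfied. It depends only on the variables in $\Lambda(b)$.

For an integer *time* $\theta\ge0$, write $\bar\theta=\theta\bmod n\in V$. A *sweep* is a sequence of independent values $Y_\theta\sim\pi_{\bar\theta}$. Its *window* $X^\tau$ is the assignment that gives the value $Y_\theta$ to the variable $\bar\theta$, for $\tau\le\theta<\tau+n$. Every window has law $\mathbb P$. Passing from $X^\tau$ to $X^{\tau+1}$ replaces $Y_\tau$ by $Y_{\tau+n}$ and changes nothing else.

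A *mark* is a pair $(b,\tau)$ with $b\in\mathcal C$ and $\bar\tau\in\mathsf{vbl}(b)$. A time $\theta$ is *live* for this mark if $\tau<\theta\le\tau+n$ and $\bar\theta\in\Lambda(b)$.

**Definition 3.2 (shape).** A *shape* $\mathcal S$ is a rooted plane tree in which each edge is solid or dashed and each node $j$ carries a bit $\delta_j$. The components formed by solid edges are its *blocks*. The top node of a block is its *head*, and heads must have $\delta_j=1$. We write $|\mathcal S|$ for the number of nodes and $d_j$ for the number of children of $j$, and put
$$\kappa(\mathcal S)=\prod_j\frac{(-1)^{1-\delta_j}}{d_j!}.$$

**Definition 3.3 (diagram).** Fix $v\in U\subseteq V$. A *diagram* of shape $\mathcal S$ assigns a mark $(b_j,\tau_j)$ to each node $j$, so that:

- the root has time $v$;
- if $j$ is a solid child of $i$, then $\tau_j$ is live for $(b_i,\tau_i)$;
- if $j$ is a dashed child of $i$, then $\tau_j\in\mathsf{vbl}(b_i)$, and in particular $\tau_j<n$.

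A diagram determines multisets of *removed variables*, one for each block and one for each node. The root block $B$ has $R_B=V\setminus U$. For a node $j$ in any block $B$,
$$R_j=R_B+\sum_{i\in B:\ \tau_i<\tau_j}\mathsf{vbl}(b_i).$$
If the head $h$ of a block $B$ is a dashed child of $i$, then
$$R_B=R_i+\{w\in\mathsf{vbl}(b_i):w<\tau_h\}.$$

The diagram is *valid* if the following hold.

- **(V1)** The nodes of each block have distinct times, and so do the dashed children of each node.
- **(V2)** If $j$ is a solid child of $i$, then $\tau_j$ is not live for any node $i'$ of their block with $\tau_{i'}<\tau_i$.
- **(V3)** Each $\mathsf{vbl}(b_j)$ is disjoint from $R_j$.

Give each block $B$ an independent sweep $Y^B$, with windows $X^{B,\tau}$. The *weight* of a valid diagram $D$ is
$$\mathsf{wt}(D)=\mathbb E\prod_B\prod_{j\in B}H_{V\setminus R_j,\ \bar\tau_j,\ b_j}\bigl(X^{B,\tau_j+\delta_j}\bigr).$$
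The constraints within a block have disjoint variables, so $0\le\mathsf{wt}(D)\le\prod_jp_{b_j}$. Summing over diagrams of shape $\mathcal S$, define
$$\mathsf{wt}(\mathcal S)=\sum_{D\text{ valid}}\mathsf{wt}(D),\qquad \mathsf{mass}(\mathcal S)=\sum_{\text{all }D}\ \prod_jp_{b_j}.$$

### 3.3 The ratio estimator

> **Algorithm 2:** $\mathsf{Ratio}(\Phi,U,v,\eta)$
>
> 1. Set $t=\lceil\log_2(2m/\eta)\rceil$.
> 2. For each shape with $|\mathcal S|\le t$, compute an estimate $\widehat{\mathsf{wt}}(\mathcal S)$ of $\mathsf{wt}(\mathcal S)$ within $\frac\eta{2m}\mathsf{mass}(\mathcal S)$.
> 3. Return $\sum_{\mathcal S}\kappa(\mathcal S)\widehat{\mathsf{wt}}(\mathcal S)$.

The next two propositions, proved in Sections 5 and 6, justify this subroutine.

**Proposition 3.4.** *Suppose that $\Phi$ has width at most $k$ and satisfies $\mathrm{LLL}(1/(48k))$. Then $\sum_{\mathcal S}|\kappa(\mathcal S)|\,\mathsf{mass}(\mathcal S)\le m$, and for every $t\ge1$,*
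$$\Bigl|r(U,v)-\sum_{|\mathcal S|\le t}\kappa(\mathcal S)\,\mathsf{wt}(\mathcal S)\Bigr|\le m2^{-t}.$$

**Proposition 3.5.** *For $|\mathcal S|\le t$ and $\eta\in(0,1)$, the number $\mathsf{wt}(\mathcal S)$ can be computed deterministically within $\eta\cdot\mathsf{mass}(\mathcal S)$ in time $(Nt/\eta)^{2^{O(k)}}$.*

## 4. A Complex Lovász Local Lemma

In this section $\Phi$ satisfies $\mathrm{LLL}(1/4)$ with vector $x$. Fix a complex number $y$ with $|y|\le1$. For $A\subseteq\mathcal C$ and $S\subseteq V$, put
$$\varphi_A=y^{\#\text{violated constraints in }A},\qquad F_A=\mathbb E[\varphi_A],\qquad \Pi_A(S)=\prod_{c\in A:\ \mathsf{vbl}(c)\cap S\ne\emptyset}\frac1{1-x_c}.$$

**Lemma 4.1.** *For every $A\subseteq\mathcal C$:*

1. *$F_A\ne0$, and $|F_A/F_{A-b}-1|\le x_b/2$ for all $b\in A$.*
2. *If $g$ depends only on the variables in $S$ and $|g|\le1$, then $|\mathbb E[g\varphi_A]|\le|F_A|\,\Pi_A(S)$.*

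*Proof.* We use induction on $|A|$. The case $A=\emptyset$ is clear. Let $b\in A$, and let $J_b$ be the indicator that $b$ is violated. We first show that, for $g$ as in part 2,
$$|\mathbb E[gJ_b\varphi_{A-b}]|\le\frac{x_b}4\,|F_{A-b}|\,\Pi_{A-b}(S). \tag{5}$$

Put $A'=A\setminus(\Gamma(b)\cup\{b\})$, and condition on a violating assignment of $\mathsf{vbl}(b)$. This does not affect $\varphi_{A'}$. The function $g\varphi_{A\cap\Gamma(b)}$ becomes a function of modulus at most $1$ of the variables in $(S\cup\Lambda(b))\setminus\mathsf{vbl}(b)$. A constraint of $A'$ that meets this set either meets $S$ or is at distance exactly two from $b$. Part 2 for $A'$ therefore gives
$$|\mathbb E[gJ_b\varphi_{A-b}]|\le p_b\,|F_{A'}|\,\Pi_{A-b}(S)\prod_{c\in\Gamma^2(b)\setminus\Gamma(b)}(1-x_c)^{-1}.$$
Part 1 for subsets of $A-b$ gives $|F_{A'}|\le|F_{A-b}|\prod_{c\in\Gamma(b)}(1-x_c)^{-1}$. Now (2) yields (5).

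We have $\varphi_A=(1-(1-y)J_b)\varphi_{A-b}$ and $|1-y|\le2$. So (5) with $g=1$ and $S=\emptyset$ proves part 1.

If no constraint of $A$ meets $S$, part 2 follows from independence. Otherwise choose $b\in A$ meeting $S$. Using (5), the induction hypothesis and part 1,
$$|\mathbb E[g\varphi_A]|\le\Bigl(1+\frac{x_b}2\Bigr)|F_{A-b}|\,\Pi_{A-b}(S)\le\frac{1+x_b/2}{1-x_b/2}\,|F_A|\,\Pi_{A-b}(S)\le|F_A|\,\Pi_A(S).\qquad\square$$

Define $\lambda(b)=2\prod_{c\in\Gamma^2(b)}(1-x_c)^{-1/2}$.

**Corollary 4.2.**

1. *The function $\ln F$ has a branch that is holomorphic near the closed unit disc, real on $[0,1]$, and bounded in modulus by $m$ on the disc.*
2. *For any $U$ and constraints $b_0,\dots,b_\ell$, we have $Z(U\setminus\bigcup_j\mathsf{vbl}(b_j))/Z(U)\le\prod_j\lambda(b_j)$.*

*Proof.* Write $F$ as a product of $m$ ratios $F_A/F_{A-b}$. Each is within $1/2$ of $1$ on the disc, so the sum of their principal logarithms proves part 1.

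For part 2, take $y=0$. Deleting a constraint $c$ multiplies $F_A$ by at most $(1-x_c/2)^{-1}\le\min\{2,(1-x_c)^{-1/2}\}$. Every deleted constraint lies in some $\Gamma(b_j)\cup\{b_j\}$. $\square$

## 5. Correctness of Counting

**Theorem 5.1.** *Under $\mathrm{LLL}(1/4)$, Algorithm 1 returns a number in $[(1-\varepsilon)Z_\Phi,(1+\varepsilon)Z_\Phi]$.*

*Proof, assuming Proposition 3.4.* By (4), each $\Phi_{z_j}$ has width $k+1$ and satisfies $\mathrm{LLL}(1/(48(k+1)))$. By Proposition 3.4, truncation and estimation each contribute at most $\eta/2$ to the error of Algorithm 2.

The function $\ln(1+r)$ is 1-Lipschitz for $r\ge0$, and $\Phi_{z_j}$ has $n+m$ variables. Hence $|\hat f_j-\ln F(1-z_j)|\le(n+m)\eta$. Lemma 3.1 and Corollary 4.2 give
$$\Bigl|\ln Z_\Phi-\sum_j\omega_j\hat f_j\Bigr|\le m\,\mathrm e^{-\beta T/2}+22^T(n+m)\eta\le\varepsilon/4.$$
Evaluating the logarithms and the exponential to polynomially many bits keeps the total logarithmic error below $\varepsilon/2$. $\square$

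The rest of this section proves Proposition 3.4.

### 5.1 The sweep identity

A *chain* for $(U,v)$ is a sequence $\gamma=(b_j,\tau_j,\delta_j)_{j=0}^\ell$ of marks with bits such that:

- $v=\tau_0<\tau_1<\dots<\tau_\ell$ and $\delta_0=1$;
- the sets $\mathsf{vbl}(b_j)$ are disjoint subsets of $U$;
- each $\tau_j$ with $j\ge1$ is live for an earlier mark.

Put $U_j=U\setminus\bigcup_{i<j}\mathsf{vbl}(b_i)$ and $U_\gamma=U_{\ell+1}$. On a single sweep, define
$$f_\gamma=\prod_{j=0}^\ell(-1)^{1-\delta_j}H_{U_j,\bar\tau_j,b_j}(X^{\tau_j+\delta_j}).$$

**Lemma 5.2.** *For every CSP formula and all $v\in U$,*
$$Z(U-v)-Z(U)=\sum_\gamma\mathbb E[f_\gamma]\,Z(U_\gamma),$$
*where the sum is over all chains for $(U,v)$.*

*Proof.* Let $u\in W\subseteq V$. Splitting according to the first violated constraint inside $W$ that contains $u$ gives the pointwise identity
$$I_{W-u}-I_W=\sum_{b:\ u\in\mathsf{vbl}(b)\subseteq W}H_{W,u,b}\;I_{W\setminus\mathsf{vbl}(b)}. \tag{6}$$
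Suppose that $\bar\sigma=u$. The windows $X^\sigma$ and $X^{\sigma+1}$ agree outside $u$. Evaluating (6) at both and subtracting,
$$I_W(X^\sigma)=I_W(X^{\sigma+1})+\sum_b\bigl(H_{W,u,b}(X^{\sigma+1})-H_{W,u,b}(X^\sigma)\bigr)I_{W\setminus\mathsf{vbl}(b)}(X^{\sigma+1}). \tag{7}$$

We claim that for every $\sigma\ge v+1$,
$$Z(U-v)-Z(U)=\sum_{\gamma:\ \tau_\ell<\sigma}\mathbb E\bigl[f_\gamma\,I_{U_\gamma}(X^\sigma)\bigr]. \tag{8}$$
For $\sigma=v+1$, this is the expectation of (6) at $X^{v+1}$. To pass from $\sigma$ to $\sigma+1$, consider the term of one chain $\gamma$. There are three cases.

- **$\bar\sigma\notin U_\gamma$.** Then $I_{U_\gamma}(X^\sigma)=I_{U_\gamma}(X^{\sigma+1})$. The chain has no extension at time $\sigma$.
- **$\bar\sigma\in U_\gamma$, and $\sigma$ is live for no mark of $\gamma$.** The $j$th factor of $f_\gamma$ reads only values $Y_\theta$ with $\tau_j\le\theta\le\tau_j+n$ and $\bar\theta\in\Lambda(b_j)$. So $f_\gamma$ reads neither $Y_\sigma$ nor $Y_{\sigma+n}$. Exchanging these two values preserves the law of the sweep, fixes $f_\gamma$, and turns $X^\sigma$ into $X^{\sigma+1}$. The term is unchanged, and again there is no extension.
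- **$\bar\sigma\in U_\gamma$, and $\sigma$ is live for a mark of $\gamma$.** Apply (7) with $W=U_\gamma$. This gives the term of $\gamma$ at $\sigma+1$, together with the terms of all its extensions by a triple $(b,\sigma,\delta)$.

This proves (8). A chain has at most $n$ marks, so all its times are below $n^2$. For $\sigma>n^2+n$, every chain appears in (8), and $X^\sigma$ is independent of every $f_\gamma$. The lemma follows. $\square$

### 5.2 Convergence of the expansion

**Lemma 5.3.** *Under the hypothesis of Proposition 3.4,*
$$\sum_{\mathcal S}|\kappa(\mathcal S)|\sum_{D\text{ of shape }\mathcal S}\ \prod_j2\lambda(b_j)p_{b_j}\le m,$$
*where $D$ ranges over all diagrams, valid or not.*

*Proof.* Consider the marked subtrees of height at most $h$ that can hang from a node with mark $(b,\tau)$, that node included. Let $M_h(b,\tau)$ be the sum of $\prod_j(2\lambda(b_j)p_{b_j}/d_j!)$ over them, and put $M_{-1}=0$. We show by induction that $M_h(b,\tau)\le x_b/(6k)$.

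A child has one of three types: dashed, solid with bit $0$, or solid with bit $1$. Its constraint $c$ meets $\Lambda(b)$, so $c\in\Gamma^2(b)\cup\{b\}$. Given the type and $c$, its time is determined by a variable of $c$, so there are at most $k$ choices. Summing over the number $d$ of children with the factor $1/d!$,
$$M_{h+1}(b,\tau)\le2\lambda(b)p_b\exp\Bigl(3k\sum_{c\in\Gamma^2(b)\cup\{b\}}\frac{x_c}{6k}\Bigr)\le8p_b\prod_{c\in\Gamma^2(b)}(1-x_c)^{-1}\le\frac{x_b}{6k}.$$
The second inequality uses $\mathrm e^{x_c/2}\le(1-x_c)^{-1/2}$ and $\mathrm e^{x_b/2}\le2$. The third is $\mathrm{LLL}(1/(48k))$. The root has at most $m$ possible marks, so the lemma follows as $h\to\infty$. $\square$

*Proof of Proposition 3.4.* The first assertion follows from Lemma 5.3. For the second, Lemma 5.2 gives
$$r(U,v)=\sum_\gamma\mathbb E[f_\gamma]\,\frac{Z(U_\gamma)}{Z(U)}. \tag{9}$$
Deleting the variables of $\gamma$ one at a time gives
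$$\frac{Z(U_\gamma)}{Z(U)}=\prod_{j=0}^{\ell}\ \prod_{w\in\mathsf{vbl}(b_j)}\Bigl(1+r\bigl(U_j\setminus\{w'\in\mathsf{vbl}(b_j):w'<w\},\,w\bigr)\Bigr). \tag{10}$$

Multiply out (10) and replace each $r$ by (9). Continue until chains are nested $t+1$ levels deep, and leave the ratios $Z(\cdot)/Z(\cdot)$ of the last level unexpanded. The result is a finite sum indexed by nested families of chains. In such a family, each variable $w$ of each mark carries at most one chain of the next level, and that chain starts at time $w$.

We turn a family into a tree. Within a chain, join each mark after the first by a solid edge to the earliest mark for which its time is live. Join the first mark of each nested chain by a dashed edge to the mark that carries it.

Every ordering of the children now gives a valid diagram, in which $V\setminus R_j$ is the set $U_j$ of the corresponding chain. These $\prod_jd_j!$ diagrams are distinct, because siblings differ in edge type or in time. Conversely, sort each block of a valid diagram by time. By (V1) and (V3) this gives a nested family, and by (V2) its tree is the one we started from.

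Hence $r(U,v)$ is the sum of $\kappa(\mathcal S)\,\mathsf{wt}(D)\,\rho(D)$ over valid diagrams with at most $t+1$ levels of blocks, where $\rho(D)$ is the product of the unexpanded ratios. If $D$ has at most $t$ nodes, then $\rho(D)=1$. In every case $0\le\rho(D)\le\prod_j\lambda(b_j)$ by Corollary 4.2. Since $\mathsf{wt}(D)\le\prod_jp_{b_j}$, Lemma 5.3 bounds the contribution of diagrams with more than $t$ nodes by $m2^{-t}$. $\square$

## 6. Efficiency of Counting

### 6.1 Tree measures

**Definition 6.1.** Let $\xi_1,\dots,\xi_M$ be variables with finite domains, indexed by the nodes of a rooted forest. A *tree measure* is a function
$$\nu(\xi)=\prod_i\nu_i(\xi_i,\xi_{\mathrm{parent}(i)})$$
given by nonnegative rational tables, where roots have no second argument. Its total mass is $\|\nu\|=\sum_\xi\nu(\xi)$.

A *polynomial of degree at most $d$* is a function $P(\xi)$ given as a sum of integer tables, one for each set of at most $d$ variables. Degrees add, at most, under multiplication.

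**Theorem 6.2.** *Let $L\ge2$ bound $M$, the domain sizes, the bit lengths of all table entries, and $1/\eta$. For $P$ of degree at most $d$, the number $\nu(P=0)$ can be computed deterministically within $\eta\|\nu\|$ in time $L^{2^{O(d+1)}}$.*

The proof is deferred to Section 7.

### 6.2 The weight of a shape

*Proof of Proposition 3.5.* We construct a tree measure $\nu$ and a polynomial $P$ of degree at most $8k+2$ such that
$$\|\nu\|=\mathsf{mass}(\mathcal S),\qquad\nu(P=0)=\mathsf{wt}(\mathcal S). \tag{11}$$
All times in a diagram of shape $\mathcal S$ are below $tn$. So only the cells $\theta<(t+1)n$ of each sweep are read.

**The measure.** Each node $j$ has a variable $\xi_j=(b_j,\tau_j,a_j)$, where $(b_j,\tau_j)$ is a mark and $a_j$ is a violating assignment of $b_j$. Its table is $\mathbb P[a_j]$ times the indicator of the root condition or parent–child condition in Definition 3.3.

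For each block $B$ and cell $\theta$, add an isolated variable $\hat Y^B_\theta$ with law $\pi_{\bar\theta}$. The total mass is $\mathsf{mass}(\mathcal S)$.

Say that a node $j\in B$ *writes* $a_j(\bar\theta)$ in cell $\theta$ if $\bar\theta\in\mathsf{vbl}(b_j)$ and $\tau_j+\delta_j\le\theta<\tau_j+\delta_j+n$. In a valid diagram no cell of a block is written twice. Let $Y^B$ be $\hat Y^B$ with the written cells overwritten. Then $Y^B$ is a sweep conditioned on the event that $X^{B,\tau_j+\delta_j}$ extends $a_j$ for every $j\in B$. That event has probability $\prod_{j\in B}\mathbb P[a_j]$.

It follows that $\mathsf{wt}(\mathcal S)$ is the $\nu$-measure of the event that the diagram is valid and

> $(\ast)$ for every block $B$ and $j\in B$, the window $X^{B,\tau_j+\delta_j}$ satisfies every $c\in\mathcal K(\bar\tau_j,b_j)$ whose variables avoid $R_j$.

**The polynomial.** Let $m_j(w)$ be the multiplicity of $w$ in $R_j$. The shape is fixed, so unfolding the definition of $R_j$ writes $m_j(w)$ as a constant plus terms of the forms
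$$\mathbf 1[\tau_i<\tau_{i'},\ w\in\mathsf{vbl}(b_i)]\qquad\text{and}\qquad\mathbf 1[w\in\mathsf{vbl}(b_i),\ w<\tau_h].$$
Thus $m_j(w)$ has degree at most $2$.

Let $P_1$ be the number of pairs that break (V1), plus the number of triples that break (V2), plus $\sum_{j,w}\mathbf 1[w\in\mathsf{vbl}(b_j)]\,m_j(w)$. It is nonnegative, has degree at most $3$, and vanishes exactly on valid diagrams.

For a value $s\in Q_{\bar\theta}$, put
$$\chi^B_\theta(s)=\sum_{i\in B}\mathbf 1[i\text{ writes }s\text{ in }\theta]+\Bigl(1-\sum_{i\in B}\mathbf 1[i\text{ writes in }\theta]\Bigr)\mathbf 1[\hat Y^B_\theta=s].$$
This has degree at most $2$. On valid diagrams it equals $\mathbf 1[Y^B_\theta=s]$. On valid diagrams, (V1) and (V3) also show that $R_j$ has no repeated element, so $1-m_j(w)=\mathbf 1[w\notin R_j]$. Define
$$P_2=\sum_{B}\sum_{j\in B}\ \sum_{\sigma\le tn}\ \sum_{c}\ \sum_{a\text{ violating }c}\mathbf 1\bigl[\tau_j+\delta_j=\sigma,\ c\in\mathcal K(\bar\tau_j,b_j)\bigr]\prod_{\substack{\sigma\le\theta<\sigma+n\\ \bar\theta\in\mathsf{vbl}(c)}}\bigl(1-m_j(\bar\theta)\bigr)\,\chi^B_\theta\bigl(a(\bar\theta)\bigr).$$
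The product has at most $k$ indices, so $P_2$ has degree at most $4k+1$. On valid diagrams, $P_2$ counts the pairs $(j,c)$ for which $(\ast)$ fails. Hence $P=P_1+P_2^2$ satisfies (11).

The number of variables, their domain sizes and all bit lengths are polynomial in $Nt$. The tables of $P$ can be written down in time $(Nt)^{O(k)}$. Theorem 6.2 completes the proof. $\square$

### 6.3 Proofs of the main theorems

*Proof of Theorem 1.1.* Correctness is Theorem 5.1. There are $2^{O(t)}$ shapes with at most $t$ nodes. So, by Proposition 3.5, Algorithm 2 runs in time $(N/\eta)^{2^{O(k)}}$. Algorithm 1 calls it $T(n+m)$ times, with $T=O(k\log(N/\varepsilon))$ and $1/\eta=(N/\varepsilon)^{O(k)}$. $\square$

*Proof of Theorem 1.3.* Only step 2 of Algorithm 2 changes. Put $\eta'=\eta/(2m)$. Both $t$ and $\log(1/\eta')$ are $O(k\log(N/\varepsilon))$.

Enumerate the values of the node variables $\xi_j$ in Section 6.2 that give valid diagrams. For each, $(\ast)$ says that none of $\mathrm{poly}(Nt)$ conjunctions of conditions $\hat Y^B_\theta=s$ holds. It suffices to estimate the probability of this event within $\eta'$.

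In general there are $(Nt)^{O(t)}$ values to enumerate. Generate each $\hat Y^B_\theta$ from $O(\log(Nt/\eta'))$ unbiased bits, with total variation error at most $\eta'/2$ overall. The event is then computed by a constant-depth circuit of size $\mathrm{poly}(Nt/\eta')$. Nisan's generator [Nis91] fools constant-depth circuits of size $S$ with error $1/S$ and seed length $\log^{O(1)}S$. Trying all seeds gives the first bound.

In the Boolean case we may assume $p\ge2^{-k}$, since otherwise $Z_\Phi=1$. Then $\Delta^2\le2^k$ by (1). Each node has $2^{O(k)}$ possible values given its parent, so there are $2^{O(kt)}$ values to enumerate.

For each outcome of the coins, $(\ast)$ is a CNF of width $k$ in unbiased bits. The generator of [DETT10] fools every width-$k$ CNF on $M$ bits with error $\eta'$ and seed length $O(\log M+k\log k\cdot\log(1/\eta'))$. For each seed we average over the coins exactly. Each conjunction contains at most one coin, so this average is $0$ or a power of $1-z_j$. The total time is $(N/\varepsilon)^{O(k^2\log k)}$. $\square$

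*Proof of Theorem 1.4.* Let $g$ be the indicator that $v$ takes the value $a$, and let $G(y)=\mathbb E[g\varphi_{\mathcal C}]/F(y)$. We want $G(0)$. At most $\Delta$ constraints contain $v$. So Lemma 4.1, with the vector $x$ from Section 2, shows that $G$ is holomorphic near the closed unit disc and that $|G|\le2$ on it.

Put $\beta=1/(48(k+1))$, and let $0<z\le\beta$. Add to $\Phi_z$ a coin of bias $\rho=\beta/(11\Delta^2)$, and a constraint that is violated when this coin and $g$ both equal $1$. The new formula $\Phi'_z$ has width at most $k+1$, degree at most $2\Delta$, and violation probability at most $\beta/(4\mathrm e\Delta^2)$. It therefore satisfies $\mathrm{LLL}(\beta)$, and so does $\Phi_z$. Also,
$$Z_{\Phi'_z}/Z_{\Phi_z}=1-\rho\,G(1-z).$$
Algorithm 2 and (3) thus give $G(1-z)$ within $\eta$ in time $(N/\eta)^{2^{O(k)}}$. Apply Lemma 3.1 with $T=\lceil\frac2\beta\ln\frac4\varepsilon\rceil$ and $\eta=22^{-T}\varepsilon/2$. $\square$

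## 7. Compression of Tree Measures

This section proves Theorem 6.2. We start with Maurey's argument, in a form that tolerates errors in the inner products.

**Lemma 7.1.** *Let $(\phi_s)$ be finitely many unit vectors in a real Hilbert space, and let $\bar\phi=\sum_s\alpha_s\phi_s$ be a given convex combination. From estimates of all $\langle\phi_s,\phi_{s'}\rangle$ within $1/K$, one can find $s_1,\dots,s_K$, in time polynomial in $K$ and the input length, such that*
$$\Bigl\|\frac1K\sum_{i=1}^K\phi_{s_i}-\bar\phi\Bigr\|\le\sqrt{20/K}.$$

*Proof.* Put $\psi_s=\phi_s-\bar\phi$. Then $\|\psi_s\|\le2$, and each $\langle\psi_s,\psi_{s'}\rangle$ is known within $4/K$.

Suppose that $s_1,\dots,s_i$ have been chosen, where $i<K$, and let $\Psi_i=\psi_{s_1}+\dots+\psi_{s_i}$. Each $\langle\Psi_i,\psi_s\rangle$ is known within $4$. Choose $s_{i+1}$ with the smallest estimate. Since $\sum_s\alpha_s\langle\Psi_i,\psi_s\rangle=0$, some true value is nonpositive, so the chosen true value is at most $8$. Hence $\|\Psi_{i+1}\|^2\le\|\Psi_i\|^2+20$, and $\|\Psi_K\|^2\le20K$. $\square$

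*Proof of Theorem 6.2.* We may assume $d\le M$, and we use induction on $d$. Compute $\|\nu\|$ by dynamic programming. The cases $d=0$ and $\|\nu\|=0$ are then trivial.

Otherwise, normalize $\nu$ to a probability distribution and discard values of probability zero. Add a root with a single value above the forest, and compute the conditional law of each variable given its parent. We must estimate $\Pr[P=0]$ within $\eta$. Put $K=\lceil20M^2/\eta^2\rceil$.

**Compressing a leaf.** Take a leaf, and condition on a value $a$ of its parent. The leaf is now independent of the tuple $\zeta$ of all other variables. Let $\alpha$ be its conditional law.

Work in the $L^2$ space of pairs $(\zeta,h)$, with the conditional law on $\zeta$ and counting measure on $h\in\mathbb Z$. For each value $s$ of the leaf, define
$$\phi_s(\zeta,h)=\mathbf 1[P(s,\zeta)=h],\qquad\text{and let}\qquad g(\zeta,h)=\mathbf 1[h=0].$$
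These are unit vectors, and
$$\Pr[P=0\mid a]=\Bigl\langle\sum_s\alpha_s\phi_s,\ g\Bigr\rangle,\qquad\langle\phi_s,\phi_{s'}\rangle=\Pr\bigl[P(s,\zeta)-P(s',\zeta)=0\mid a\bigr].$$

In $P(s,\zeta)-P(s',\zeta)$, the tables that do not involve the leaf cancel. Each remaining table involves at most $d-1$ variables of $\zeta$. The conditional law of $\zeta$ is the normalization of a tree measure: delete the leaf, and multiply its parent's table by the indicator of $a$. So the induction hypothesis estimates every inner product within $1/K$.

Apply Lemma 7.1, and replace $\alpha$ by the uniform distribution on $s_1,\dots,s_K$. Do this for every $a$, and discard the values of the leaf that are no longer used. The law of $\zeta$ is unchanged. By Cauchy–Schwarz, $\Pr[P=0]$ changes by at most $\sqrt{20/K}\le\eta/M$.

**Contracting the tree.** While more than one non-root variable remains, take a deepest leaf.

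- If it has a sibling, that sibling is also a leaf. Merge the two.
- Otherwise, merge it with its parent, which is not the root.

In both cases the merged variable is a leaf whose value is the pair of old values. Merging preserves the distribution and the tree structure, and it does not raise the degree of $P$. Compress the new leaf after each merge.

When one non-root variable remains, compute $\Pr[P=0]$ directly. There were fewer than $M$ compressions, so the total error is at most $\eta$.

**Running time.** Merged variables are always leaves. So every parent is an original variable or the root, and has at most $L$ values. A merged leaf therefore has at most $LK$ values after compression, and at most $(LK)^2$ before it.

There are at most $ML(LK)^4$ recursive calls. In each, the domain sizes, bit lengths and inverse accuracy are $L^{O(1)}$, and the tables take time $L^{O(d)}$ to write. The running time satisfies
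$$\mathsf{time}_d(L)\le L^{O(d)}+L^{O(1)}\,\mathsf{time}_{d-1}\bigl(L^{O(1)}\bigr)$$
with absolute constants. This gives $\mathsf{time}_d(L)\le L^{2^{O(d+1)}}$. $\square$

## 8. Conclusion and Open Problems

For CSPs of any fixed width, approximate counting at the optimal scale $p\Delta^2\lesssim1$ does not need randomness. This holds for arbitrary degrees, domain sizes and product distributions, and under the asymmetric criterion. Three questions remain.

- Can the exponent $2^{O(k)}$ in Theorem 1.1 be made polynomial in $k$? The loss comes from Section 7, where each drop in degree raises the required accuracy to a constant power.
- Appendix B reduces DNF counting to the counting LLL of unbounded width. Is there a polynomial-time reduction in the other direction?
- Can the compression be parallelized, giving an NC approximation scheme for fixed width?

## Appendix A. Extrapolation in the Disc

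*Proof of Lemma 3.1.* Put $y_j=1-z_j$, and define
$$\mathfrak B(y)=\prod_{j=1}^T\frac{y-y_j}{1-y_jy},\qquad\omega_j=-\frac{\mathfrak B(0)}{y_j\mathfrak B'(y_j)}.$$
By the residue theorem,
$$f(0)-\sum_j\omega_jf(y_j)=\frac1{2\pi i}\oint_{|y|=1}\frac{f(y)\,\mathfrak B(0)}{y\,\mathfrak B(y)}\,dy.$$
On the unit circle $|\mathfrak B|=1$, and $|\mathfrak B(0)|\le(1-\beta/2)^T$. This proves the error bound.

For the coefficients, use $|\mathfrak B(0)/y_j|\le1$, $\;1-y_iy_j\le2\beta$ and $|y_i-y_j|=\beta|i-j|/(2T)$. These give
$$|\omega_j|\le\prod_{i\ne j}\frac{1-y_iy_j}{|y_i-y_j|}\le\frac{(4T)^{T-1}}{(j-1)!\,(T-j)!}.$$
Summing over $j$ gives at most $(8T)^{T-1}/(T-1)!\le(8\mathrm e)^T\le22^T$. $\square$

## Appendix B. The Dependence on the Width

**Proposition B.1.**

1. *Let $q^k\ge12$. A deterministic algorithm that accesses constraints only by evaluating them on full assignments needs $q^k/2$ evaluations to approximate $Z_\Phi$ under (1) with $\varepsilon=1/100$.*
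2. *Suppose that $Z_\Phi$ can be approximated deterministically in time $\mathrm{poly}(N,2^k,1/\varepsilon)$ for all CNF formulas on uniform bits that satisfy (1). Then DNF counting has an FPTAS.*

*Proof.* For part 1, take one constraint on $k$ uniform variables, and answer "satisfied" to every query. After fewer than $q^k/2$ queries, the answers are consistent both with $p=0$ and with $p=\lfloor q^k/12\rfloor/q^k\ge1/24$. Both instances satisfy (1), and no output is accurate for both.

For part 2, let $\psi=t_1\vee\dots\vee t_M$ be a DNF. We first estimate $\mathbb P[\psi]$ within additive error $\eta$. Delete the terms with more than $\log_2(2M/\eta)$ literals. The resulting DNF $\psi'$ has probability within $\eta/2$ of $\mathbb P[\psi]$.

Add the same $s=\lceil\log_2(4\mathrm eM^2)\rceil$ new positive literals to every remaining term, and let $\Phi$ forbid these terms. Then $\Delta\le M$ and $p\le2^{-s}$, so (1) holds. Also $2^k=\mathrm{poly}(M/\eta)$ and $Z_\Phi=1-2^{-s}\mathbb P[\psi']$. Taking $\varepsilon=2^{-s}\eta/2$ gives the additive estimate in polynomial time.

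To obtain relative error, use the Karp–Luby decomposition [KL83]:
$$\mathbb P[\psi]=\sum_i\mathbb P[t_i]\bigl(1-\mathbb P[t_1\vee\dots\vee t_{i-1}\mid t_i]\bigr).$$
Each conditional probability is that of a DNF, and $\sum_i\mathbb P[t_i]\le M\,\mathbb P[\psi]$. So additive error $\eta$ in each gives relative error at most $M\eta$. $\square$
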